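# Highly connected subgraphs near degree $3k$: their size, and the minimum degree threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Krone conjectured that average degree $(3+\frac38\sigma^2)k-1$ forces a $(k+1)$-connected subgraph on more than $(1+\sigma)k$ vertices. We prove this with $\frac12$ in place of $\frac38$, and show that it fails for every constant below $0.386$. So the conjecture is false as stated, but the threshold factor is $3+\Theta(\sigma^2)$ as $\sigma\to0$. The case $\sigma=0$ is Mader's conjecture. We also prove Krone's conjecture that the minimum degree threshold is strictly lower: for some absolute $\varepsilon>0$, minimum degree $(3-\varepsilon)k-1$ forces a $(k+1)$-connected subgraph, even one on more than $(1+\varepsilon)k$ vertices.

---

Which degree conditions force a $(k+1)$-connected subgraph, and how large a subgraph do they force? For $\sigma\ge0$, let $\delta^*(\sigma)$ be the infimum of all $\delta$ such that, for every $k$, every graph with average degree at least $\delta k-1$ has a $(k+1)$-connected subgraph on more than $(1+\sigma)k$ vertices.

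Mader [6] showed that the factor $2+\sqrt2$ suffices for a $(k+1)$-connected subgraph, and conjectured [7] that $3$ is the right factor. Yuster [8] reached $\frac{193}{60}$, and Bernshteyn and Kostochka [1] reached $\frac{19}{6}$. Carmesin [2] studied $\sigma=1$. Krone [3] determined $\delta^*(\sigma)=2+\sigma+\frac1{3\sigma}$ for $\sigma\ge1$, proved $\delta^*(0.2)\le3.109$, and conjectured that $\delta^*(\sigma)\le3+\frac38\sigma^2$ for all $\sigma$. We prove a bound of this shape on the whole remaining range.

**Theorem 1.** *Let $k\in\mathbb N$ and $0\le\sigma\le1$. Every graph with average degree at least $(3+\frac12\sigma^2)k-1$ has a $(k+1)$-connected subgraph on more than $(1+\sigma)k$ vertices.*

For $\sigma=0.2$, the factor is $3.02$. The constant $\frac12$ cannot be replaced by $\frac38$:

**Theorem 1b.** *For all sufficiently small $\sigma>0$, we have $\delta^*(\sigma)\ge3+0.386\,\sigma^2$. For $\sigma=\frac1{24}$, we have $\delta^*(\sigma)\ge3+0.383\,\sigma^2$.*

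For the minimum degree, Krone [4] proved that $3k-1$ suffices and that $\frac{17}{6}k-O(1)$ does not. He conjectured that some factor below $3$ suffices. This does not follow from any average degree bound, because Mader's examples have average degree arbitrarily close to $3k-1$. We prove the conjecture, together with a size guarantee.

**Theorem 2.** *There is an $\varepsilon>0$ such that, for every $k\in\mathbb N$, every graph with minimum degree at least $(3-\varepsilon)k-1$ has a $(k+1)$-connected subgraph on more than $(1+\varepsilon)k$ vertices.*

Section 1 deduces Theorem 1 from a stronger statement, which is proved in Section 2. Theorem 2 is proved in Section 3, and Theorem 1b in Section 4.

## 1 Vector labellings and a strengthening

We use the normalization of [1] and, as in [3], count ordered pairs and loops. Fix $k$ and a graph $G$. For a vertex set $P$, let $E(P)$ be the set of all $(u,v)\in P^2$ such that $u=v$ or $uv$ is an edge. Put
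$$\bar v(P)=|P|/k,\qquad \bar e(P)=|E(P)|/k^2 .$$
We call $\bar v(P)$ the *size* of $P$ and $\bar v(P)-1$ its *excess*. An integral over a set of vertices means the sum divided by $k$. An integral over a set of pairs means the sum divided by $k^2$. The graph $G$ has average degree at least $\delta k-1$ if and only if $\bar e(G)\ge\delta\,\bar v(G)$.

A *$k$-separation* of $P$ is a pair $(A,B)$ of proper subsets with $A\cup B=P$, $|A\cap B|=k$ and no edge between $A\setminus B$ and $B\setminus A$. The excesses of $A$ and $B$ are positive and add up to that of $P$.

Call $G$ *$\sigma$-fragile* if it has no $(k+1)$-connected subgraph on more than $(1+\sigma)k$ vertices. If $G$ is $\sigma$-fragile and $\sigma k\ge1$, then every set of excess greater than $\sigma$ has a $k$-separation.

Carmesin [2] and Krone [3] strengthen the induction by recording missing edges inside separators. We record this information with vectors, in a way reminiscent of Lovász's orthonormal representations [5]. A *labelling* $f$ assigns to each vertex a vector in some $\mathbb R^d$ with nonnegative entries and norm at most $1$. It defines
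$$p(u,v)=\langle f(u),f(v)\rangle\in[0,1],\qquad w(u,v)=\sqrt{1-p(u,v)} .$$

**Theorem 1a.** *Let $\frac1k\le\sigma\le1$ and $\delta=3+\frac12\sigma^2$, and let $G$ be $\sigma$-fragile. Let $B=T\,\dot\cup\,C$ be a vertex set with $|T|=k$ and $b=\bar v(C)>0$. Let $R\ge\max\{1,b\}$ and $\alpha=b/R$. Then every labelling $f$ of $B$ satisfies*
$$\alpha\int_{E(T)}w+\int_{E(B)\setminus E(T)}w+\frac1{2b}\Big(\Big\|\alpha\int_Tf+\int_Cf\Big\|^2-\alpha^2\Big)\ \le\ \delta b.\tag{1}$$

Taking $f=0$ gives
$$\bar e(B)\le\Big(1-\frac bR\Big)\bar e(T)+\delta b+\frac b{2R^2},\tag{2}$$
and letting $R\to\infty$ gives
$$\bar e(B)-\bar e(T)\le\delta b.\tag{3}$$

**Proof of Theorem 1.** Let $G$ be $\sigma$-fragile with excess $g$. We must show $\bar e(G)<(3+\frac12\sigma^2)(1+g)$. This is clear for $g\le0$. For $g>0$ and $\sigma k\ge1$, it follows from (3), since $\bar e(T)\le1$.

Let $\sigma k<1$. Then $G$ has no $(k+1)$-connected subgraph at all, so it is $\frac1k$-fragile. For a set $B$ of excess $b>0$, write $\operatorname{ex}(B)=\bar e(B)-3b$. Every $k$-set $T$ has $\bar e(T)\ge\frac1k$ because of the loops. If $b\le k$ and $T\subseteq B$ is a $k$-set, then (2) with $\sigma=\frac1k$ and $R=k$ gives
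$$\operatorname{ex}(B)\le\bar e(T)-\frac bk\Big(\bar e(T)-\frac1k\Big)\le\bar e(T).\tag{4}$$

We show by induction that $\operatorname{ex}(P)\le\frac1k$ whenever $P$ has excess at least $k$. For excess exactly $k$, this is (4). Otherwise, take a $k$-separation $(A,B)$ of $P$ with excesses $a\ge b$ and $T=A\cap B$. Then
$$\operatorname{ex}(P)=\operatorname{ex}(A)+\operatorname{ex}(B)-\bar e(T).$$
If $a\ge k$, then $\operatorname{ex}(A)\le\frac1k$ by induction, and $\operatorname{ex}(B)\le\bar e(T)$ by (4) or by induction. If $a<k$, then (4) for both sides gives
$$\operatorname{ex}(P)\le\bar e(T)-\frac{a+b}k\Big(\bar e(T)-\frac1k\Big)\le\frac1k.$$
This completes the induction. Together with (4), it shows $\bar e(G)\le3g+1<3(1+g)$. $\square$

The bound $\operatorname{ex}(G)\le\frac1k$ is the exact form of Mader's conjecture: a graph on $n\ge k^2+k$ vertices without a $(k+1)$-connected subgraph has at most $\frac12(3k-1)(n-k)$ edges.

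## 2 Proof of Theorem 1a

The main tool is a random descent through the separations. Its probabilities are chosen so that a prescribed total weight never changes.

**Lemma 1.** *Let $G$ be $\sigma$-fragile with $\sigma k\ge1$. Let $P$ have excess $g\ge0$, and let $m:P\to(0,\infty)$. There is a random function $y:P\to[0,\infty)$, with finitely many outcomes, such that the following hold for $J(u,v)=\mathbb E\,[y(u)y(v)]$:*

1. *$\mathbb E\,y(v)=1$ for every $v\in P$;*
2. *$\int_Pmy=\int_Pm$ for every outcome;*
3. *$J\ge1$ on $E(P)$;*
4. *$\int_{E(P)}1/J\le1+2g+\sigma^2$.*

**Proof.** We use induction on $|P|$. If $g\le\sigma$, take $y\equiv1$.

Otherwise, let $(A,B)$ be a $k$-separation of $P$ with excesses $a,b$. Put $T=A\cap B$, $A'=A\setminus T$ and $B'=B\setminus T$, and let
$$\theta=\int_{A'}m\Big/\int_{A'\cup B'}m\ \in(0,1).$$
Apply the induction hypothesis to $A$, with weight $m/\theta$ on $A'$ and $m$ on $T$, to get $y_A$ and $J_A$. Obtain $y_B$ and $J_B$ in the same way, with $1-\theta$ in place of $\theta$.

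With probability $\theta$, let $y$ equal $y_A/\theta$ on $A'$, $y_A$ on $T$ and $0$ on $B'$. Otherwise, define $y$ symmetrically from $y_B$. Property 1 is immediate. In the first alternative,
$$\int_Pmy=\frac1\theta\int_{A'}m+\int_Tm=\int_Pm,$$
and the second is symmetric. This gives property 2.

We have
$$J=J_A/\theta\ \text{ on }A'\times A',\qquad J=J_A\ \text{ on }A'\times T,\qquad J=\theta J_A+(1-\theta)J_B\ \text{ on }T\times T,$$
and the corresponding formulas for $B'$. These give property 3.

On $E(T)$, convexity gives $1/J\le\theta/J_A+(1-\theta)/J_B$. On the pairs of $E(P)$ between $A'$ and $T$, which have total measure at most $2a$, we have $1/J\le\theta/J_A+(1-\theta)$. Treating $B'$ likewise, we obtain
$$\int_{E(P)}\frac1J\le\theta(1+2a+\sigma^2)+(1-\theta)\,2a+(1-\theta)(1+2b+\sigma^2)+\theta\,2b=1+2g+\sigma^2.\qquad\square$$

We prove (1) by induction on $|B|$. Write $F=\alpha\int_Tf+\int_Cf$.

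### The base case $b\le1$

Put
$$t=\max\{1/R,\,b\}\le1,\qquad \beta=tb\ge\alpha,\qquad \kappa=1-\tfrac12(t+b)\ge0.$$
Apply Lemma 1 to $B$, with $m=\beta$ on $T$ and $m=1$ on $C$. Let $c=\alpha$ on $T$ and $c=1$ on $C$. Since $F=\mathbb E\int_Bcyf$, Jensen's inequality gives
$$\|F\|^2\le\int_{B^2}c(u)c(v)\,J(u,v)\,p(u,v).$$
We insert this into the left side of (1) and bound the contribution of each pair. As $p=1-w^2$, every $U>0$ satisfies
$$w+\frac{Up}2\le\frac U2+\frac1{2U}.\tag{5}$$

For a pair in $E(T)$, (5) with $U=\alpha J/b$ gives
$$\alpha w+\frac{\alpha^2Jp}{2b}\le\frac{\alpha^2J}{2b}+\frac b{2J}.$$
For a pair in $E(C)$, (5) with $U=J/b$ gives
$$w+\frac{Jp}{2b}\le\frac J{2b}+\frac b{2J}.$$
For an adjacent pair between $T$ and $C$, we claim that
$$w+\frac{\alpha Jp}{2b}=w+\frac{Jp}{2R}\ \le\ 1+\frac{(J-1)(tJ-b)}{2J}=\frac{\beta J}{2b}+\frac b{2J}+\kappa.$$
Here $J\ge1$ and $t\ge b$. If $J\le R$, the left side is at most $w+\frac p2\le1$, and the claim follows. If $J>R$, then (5), $R\ge1$ and $t\ge1/R$ bound the left side by
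$$1+\frac{(J-R)^2}{2JR}\le1+\frac{t(J-1)^2}{2J}\le1+\frac{(J-1)(tJ-b)}{2J}.$$

A non-adjacent pair has no $w$-term. Since $p\le1$ and $\alpha\le\beta$, it contributes at most $\frac{\alpha^2J}{2b}$, $\frac J{2b}$ or $\frac{\beta J}{2b}$, according to its position.

Let $Y_T=\int_Ty$ and $Y_C=\int_Cy$. Summing over all pairs and using property 4, the left side of (1) is at most
$$\frac1{2b}\Big(\mathbb E\big[\alpha^2Y_T^2+2\beta Y_TY_C+Y_C^2\big]-\alpha^2\Big)+\frac b2(1+2b+\sigma^2)+2b\kappa.$$
By property 2, $\beta Y_T+Y_C=\beta+b$. By property 1, $\mathbb E\,Y_T^2\ge1$. So the expectation equals
$$(\beta+b)^2-(\beta^2-\alpha^2)\,\mathbb E\,Y_T^2\le\alpha^2+2\beta b+b^2.$$
The left side of (1) is therefore at most
$$\Big(\beta+\frac b2\Big)+\Big(\frac b2+b^2+\frac{\sigma^2b}2\Big)+\big(2b-\beta-b^2\big)=\delta b.$$

### The induction step $b>1$

Define a labelling with one more coordinate:
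$$f'(v)=\big(\alpha f(v),\sqrt{1-\alpha^2}\,\big)\ \text{ for }v\in T,\qquad f'(v)=(f(v),0)\ \text{ for }v\in C.$$
Its weights satisfy $w'=\alpha w$ on $T^2$ and $w'\ge w$ elsewhere. Moreover, $F'=\int_Bf'$ satisfies $\|F'\|^2=\|F\|^2+1-\alpha^2$. So it suffices to prove
$$\int_{E(B)}w'+\frac{\|F'\|^2-1}{2b}\le\delta b.\tag{6}$$

Since $b>1\ge\sigma$, the set $B$ has a $k$-separation $(B_1,B_2)$, say with excesses $b_1,b_2$ and separator $S$. Apply the induction hypothesis to $B_i$, $S$ and $f'$ with $R=b$, so that $\alpha_i=b_i/b$. The vectors $F_i=\alpha_i\int_Sf'+\int_{B_i\setminus S}f'$ add up to $F'$, and $\alpha_1+\alpha_2=1$. Adding the two inequalities gives
$$\int_{E(B)}w'+\frac{\|F_1\|^2}{2b_1}+\frac{\|F_2\|^2}{2b_2}-\frac1{2b}\le\delta b.$$
By Cauchy–Schwarz, $\|F_1\|^2/b_1+\|F_2\|^2/b_2\ge\|F'\|^2/b$. This proves (6), and hence Theorem 1a. $\square$

## 3 Proof of Theorem 2

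Choose constants $1\gg\gamma\gg s\gg\varepsilon>0$, each sufficiently small in terms of the previous ones. Constants in $O(\cdot)$ are absolute.

If $\varepsilon k<1$, the minimum degree is at least $3k-1$. Theorem 1 then gives a $(k+1)$-connected subgraph, which has at least $k+2>(1+\varepsilon)k$ vertices. So assume $\varepsilon k\ge1$, and let $G$ be $\varepsilon$-fragile.

For $v\in P$, let $d_P(v)$ be the size of the closed neighbourhood of $v$ in $P$. Let $x_P(v)=\bar v(P)-d_P(v)$ be the size of its set of non-neighbours. Write $z_+=\max\{z,0\}$ and $[z]=\min\{z_+,1\}$, and put
$$M(P)=\int_P[3-d_P],\qquad\Phi(P)=\int_P[3-\varepsilon-d_P],\qquad D(P)=\int_P(3-\varepsilon-d_P)_+ .$$
The capped penalty $M$ is Krone's [4]. We combine a capped and an uncapped penalty:
$$\Psi=\Phi+sD,\qquad\theta=2+3s,\qquad\eta=\gamma s/4.$$

**Theorem 2a.** *Every set $P$ of excess at least $1+\gamma$ satisfies $\Psi(P)\ge\theta+\eta$.*

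A graph with minimum degree at least $(3-\varepsilon)k-1$ has excess at least $2-\varepsilon$ and $\Psi=0$. So Theorem 2a implies Theorem 2.

### Penalties and separations

The first lemma and its proof are from [4].

**Lemma 2.** *If $P$ has excess $g\ge1$, then $M(P)\ge2$.*

**Proof.** We use induction. If $g=1$, every vertex has penalty $1$. Otherwise, take a $k$-separation $(A,B)$ with excesses $a\ge b$ and $T=A\cap B$.

- If $a\le1$, vertices outside $T$ have penalty $1$, and those in $T$ have penalty at least $2-g$. The total is at least $2$.
- If $b\le1<a$, passing from $A$ to $P$ adds $b$ on $B\setminus T$ and loses at most $b$ on $T$. So $M(P)\ge M(A)\ge2$.
- If $b>1$, then $M(P)\ge M(A)+M(B)-2\ge2$. $\square$

**Lemma 3.** *Let $(A,B)$ be a $k$-separation of $P$ with $T=A\cap B$. Let $b$ be the excess of $B$, and let $\ell=3b-\bar e(B)+\bar e(T)$. Then*

1. *$\Psi(P)\ge\Psi(A)+\Psi(B)-\theta$;*
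2. *$\Psi(P)\ge\Psi(A)+s\ell-2\varepsilon b$, and $\ell\ge-\varepsilon b$.*

**Proof.** Only vertices of $T$ have different degrees in $P$ and in a side. Clearly $\Phi(P)\ge\Phi(A)+\Phi(B)-2$. On $T$ we have $d_A+d_B\ge d_P$, so with $d=3-\varepsilon$,
$$(d-d_A)_++(d-d_B)_+\le d+(d-d_P)_+.$$
Hence $D(P)\ge D(A)+D(B)-3$, which proves the first part.

Let $C=B\setminus T$. We have $\int_C[3-d_B]\ge\min\{b,1\}$. This is immediate for $b\le1$, and follows from Lemma 2 for $b>1$. Passing from $A$ to $P$ lowers the capped penalty of each vertex of $T$ by at most $\min\{b,1\}$. Thus $\Phi(P)\ge\Phi(A)-\varepsilon b$. Also,
$$D(P)-D(A)\ge(3-\varepsilon)b-\int_Cd_B-\int_T(d_P-d_A)=\ell-\varepsilon b.$$
Finally, $\ell\ge-\frac12\varepsilon^2b$ by (3). $\square$

The next lemma says that about $k$ almost universal vertices force the remaining vertices to be almost independent.

**Lemma 4.** *Let $\varepsilon^2\le\xi\le1$ and $U\subseteq P$. If $\bar v(P)\le4$, $\bar v(U)\ge1-\xi$ and $\int_Ux_P\le\xi$, then $\bar e(P\setminus U)\le68\sqrt\xi$.*

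**Proof.** Put $\nu=\sqrt\xi\ge\varepsilon\ge\frac1k$ and $j=\lceil4\nu k\rceil\le5\nu k$. Let $U'=\{v\in U:x_P(v)\le\nu\}$. Let $Y$ consist of the vertices of $P\setminus U$ whose non-neighbours in $U$ have size at most $\nu$. By Markov's inequality, $\bar v(U')\ge1-2\nu$ and $\bar v(P\setminus(U\cup Y))\le\nu$.

Suppose that $H\subseteq Y$ induces a $(j+1)$-connected graph. Then $U'\cup H$ has excess greater than $2\nu$, so it has a $k$-separation. Let $S$ be the separator, and let $X,X'$ be the two nonempty parts outside $S$. Their sizes add up to more than $2\nu$.

Every vertex of $U'\cup H$ is non-adjacent to a part of $U'$ of size at most $\nu$. So $X\cap U'$ and $X'\cap U'$ each have size at most $\nu$. Hence $\bar v(S\cap U')\ge1-4\nu$, and $|S\cap H|\le j$. Thus $H\setminus S$ is connected, say contained in $X$. Then $X'\subseteq U'$, so $\bar v(X')\le\nu$. A vertex of $X'$ is non-adjacent to all of $X$, so $\bar v(X)\le\nu$ too. This is a contradiction.

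So there is no such $H$. Theorem 1, applied with $j$ in place of $k$ and $\sigma=0$, gives $\bar e(Y)\le3\frac jk\bar v(Y)\le60\nu$. The other pairs in $P\setminus U$ contribute at most $8\nu$. $\square$

### The base case

**Lemma 5.** *Let $P$ have excess $g\ge1+\gamma$ and a $k$-separation whose sides both have excess less than $1+\gamma$. Then $\Psi(P)\ge\theta+2\eta$.*

**Proof.** Write $t=g-1\ge\gamma$ and $x=x_P$, and note that $\bar v(P)\le4$. As $\Psi(P)\ge M(P)-4\varepsilon$, we may assume $M(P)<2+4s$. It suffices to show
$$\bar e(P)\le1+2g+t/4.\tag{7}$$
Indeed, (7) gives $D(P)\ge3+\frac34\gamma-4\varepsilon$, and Lemma 2 gives $\Phi(P)\ge2-4\varepsilon$.

**Case I: $t\le\frac1{10}$.** Here $[3-d_P]=1-t+\min\{x,t\}$, so
$$\int_P\min\{x,t\}\le t(1+t)+4s.$$
Let $U=\{v\in P:x(v)<t\}$, and write $\bar v(U)=1+u$. Since $\bar v(P\setminus U)=1+t-u$, we obtain
$$\int_Ux\le tu+4s.\tag{8}$$
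In particular, $u\ge-4s/\gamma$.

We claim that $u\le5s$. Assume $u>0$. Let $H$ consist of the vertices of $P\setminus U$ whose non-neighbours in $U$ have size less than $u$.

Suppose $u+\bar v(H)\ge2t$. Then $U\cup H$ has a $k$-separation. Let $X,X'$ be its parts outside the separator, where $\bar v(X)\ge t$. Every vertex of $X'$ has $x\ge t$, so $X'\subseteq H$. The definition of $H$ now gives $\bar v(X\cap U)<u$. But $U\setminus X$ lies in the separator, so $\bar v(U)<1+u$, a contradiction.

Thus $\bar v(P\setminus(U\cup H))>1-t$, and so $\int_Ux\ge u(1-t)$. With (8), this proves the claim.

Lemma 4 now applies with $\xi=5s/\gamma$, and gives
$$\bar e(P)\le(1+g)^2-(g-u)^2+68\sqrt{5s/\gamma}\le1+2g+11s+68\sqrt{5s/\gamma}.$$
This implies (7).

**Case II: $t>\frac1{10}$.** Let $T$ be the given separator. Outside $T$, we have $[3-d_P]\ge1-\gamma$. On $T$, we have $[3-d_P]\ge2-g+\min\{x,t\}$. As $g\le3$ and $\min\{x,t\}\ge x/40$,
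$$2+4s>M(P)\ge2-3\gamma+\frac1{40}\int_Tx.$$
So $\int_Tx=O(\gamma)$. Lemma 4 gives $\bar e(P)\le1+2g+O(\sqrt\gamma)$, which implies (7). $\square$

### Proof of Theorem 2a

Let $P_0$ be a smallest counterexample. We construct sets $P_0\supset P_1\supset\cdots$, all of excess at least $1+\gamma$, until the removed vertices have total size at least $3$.

Given $P_i$, take a $k$-separation $(A_i,B_i)$ with excesses $a_i\ge b_i$. If $a_i<1+\gamma$, then $\Psi(P_i)\ge\theta+2\eta$ by Lemma 5. If $b_i\ge1+\gamma$, the same bound follows from Lemma 3(1) and minimality. In either case, applying Lemma 3(2) to the earlier steps gives
$$\Psi(P_0)\ge\Psi(P_i)-9\varepsilon>\theta+\eta,$$
a contradiction. Hence $b_i<1+\gamma\le a_i$, and we put $P_{i+1}=A_i$.

Let $P_n$ be the last set, so that $3\le\sum b_i<5$. Write $T_i=A_i\cap B_i$ and $C_i=B_i\setminus T_i$, and let $\ell_i$ be as in Lemma 3. By minimality, $\Psi(P_n)>\Psi(P_0)$. So Lemma 3(2) gives $\sum\ell_i\le10\varepsilon/s$, and then
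$$\sum(\ell_i)_+\le10\varepsilon/s+5\varepsilon\le\gamma.$$
On the other hand,
$$\ell_i=b_i(1-b_i)+N_i,$$
where $N_i$ is the measure of the ordered non-adjacent pairs in $B_i^2\setminus T_i^2$.

Call $i$ *big* if $b_i>\frac12$. There are at most $10$ big indices, and the other indices satisfy $\sum b_i\le2\gamma$. For big $i$, we have $b_i\ge1-2\gamma$ and $N_i\le3\gamma$. Lemma 4, applied to $C_i\subseteq B_i$, gives $\bar e(T_i)=O(\sqrt\gamma)$.

So for big $i$ and $j$, the set $T_i$ is almost independent, while $C_j$ is almost a clique. Precisely,
$$\bar v(T_i\cap C_j)^2\le\bar e(T_i)+N_j=O(\sqrt\gamma).$$
Let $Z$ consist of the vertices that lie in $C_j$ for some big $j$, but in $T_i$ for no big $i$. Then $\bar v(Z)\ge3-O(\gamma^{1/4})$.

Consider $v\in Z\cap C_j$. Each neighbour of $v$ in $P_0$ lies in $B_j$, or in some $C_i$ with $i<j$ and $v\in T_i$. Such an $i$ is not big, so $d_{P_0}(v)\le2+3\gamma$. Therefore
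$$\Psi(P_0)\ge(1-3\gamma-\varepsilon)\,\bar v(Z)\ge3-O(\gamma^{1/4})>\theta+\eta.$$
This contradiction proves Theorem 2a. $\square$

## 4 Sharpness and remaining questions

**Proof of Theorem 1b.** Fix integers $m\ge24$ and $p,q$ with $\frac78m\le p\le m\le q$, and put $h=m+q-p$. Fix $L\in\mathbb N$, and take $k$ such that all sizes below correspond to whole numbers of vertices. We repeatedly use that gluing two $\frac1m$-fragile graphs along $k$ vertices gives a $\frac1m$-fragile graph.

**The initial graph.** Take disjoint cliques $Z_1,\dots,Z_m$ of size $\frac1m$, and disjoint cliques $K_1,\dots,K_q$ of size $1$. In each $K_j$, reserve pairwise disjoint sets:

- $W_{j,r}$ of size $\frac1r$, for $p\le r\le m$;
- $X_{j,0}$ of size $\frac1h$;
- $X_{j,l}$ of size $\frac1{2^lq}$, for $1\le l<L$.

Their total size is at most $\frac17+\frac1{21}+\frac1{24}+\frac1{24}<1$, so they fit. For $p\le r\le m$, let $T_r=W_{1,r}\cup\dots\cup W_{r,r}$, a set of size $1$. The graph $G_0$ is obtained as follows.

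- Join $K_1,\dots,K_p$ completely to $Z_1\cup\dots\cup Z_m$.
- For $p\le r<m$, join $K_{r+1}$ completely to $T_r$. Inside $K_{r+1}$, delete all edges between two disjoint sets of sizes $\frac1m$ and $\frac1r-\frac1m$.
- Join $K_{m+1},\dots,K_q$ completely to $T_m$.

An edge between $K_j$ and $K_{j'}$ with $j<j'$ has its end in $K_j$ inside $W_{j,\min\{j'-1,m\}}$. So there are no edges between the $r$ parts of $T_r$.

To see that $G_0$ is $\frac1m$-fragile, add the $K_j$ in order. Each is attached along a $k$-set, and $K_j$ separates the parts of that set from each other. It therefore suffices to consider $K_j$ together with one part. If that part has size $\frac1m$, the union has size $1+\frac1m$. If it has size $\frac1r>\frac1m$, the deleted edges give a $k$-separation of the union with excesses $\frac1m$ and $\frac1r-\frac1m\le\frac1m$.

The graph $G_0$ has excess $q$, and
$$\bar e(G_0)=3q+e_0,\qquad e_0=\frac1m-\frac2m\sum_{r=p}^{m-1}\Big(\frac1r-\frac1m\Big).$$

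**Doubling.** As in Carmesin's construction [2], let $G_{l+1}$ consist of two copies of $G_l$ glued along a $k$-set $S_l$.

Let $S_0$ consist of a subset of size $\frac1h$ of each $Z_i$, together with $X_{p+1,0},\dots,X_{q,0}$. There are no edges between these $h$ parts, so $\bar e(S_0)\le\frac1h$. The gain over $\frac38$ comes from this step: when $p<m$, we have $h>q$.

For $l\ge1$, let $S_l$ be the union of all $2^l$ copies of $X_{1,l},\dots,X_{q,l}$. Again there are no edges between the parts, so $\bar e(S_l)\le\frac1{2^lq}$.

The graph $G_L$ is $\frac1m$-fragile and has excess $2^Lq$. From $\bar e(G_{l+1})=2\bar e(G_l)-\bar e(S_l)$, we obtain
$$\bar e(G_L)\ge2^Lq\,(3+\lambda),\qquad\lambda=\frac1q\Big(e_0-\frac1{2h}-\frac1{6q}\Big).$$
Letting $L\to\infty$ shows that $\delta^*(\sigma)\ge3+\lambda$ for every $\sigma\ge\frac1m$.

**The parameters.** For $(m,p,q)=(24,22,32)$, we have $h=34$ and $m^2\lambda=0.3831\ldots$. For small $\sigma$, take $m=\lceil1/\sigma\rceil$, $p=\lceil\frac78m\rceil$ and $q=\lceil\frac43m\rceil$. As $\sigma\to0$,
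$$\frac\lambda{\sigma^2}\ \longrightarrow\ \frac34\Big(1-2\Big(\ln\frac87-\frac18\Big)-\frac{12}{35}-\frac18\Big)=0.3863\ldots\qquad\square$$

Two constants remain undetermined. For small $\sigma$, the ratio $(\delta^*(\sigma)-3)/\sigma^2$ lies between $0.386$ and $\frac12$, and we do not know whether it converges. The optimal minimum degree factor for a $(k+1)$-connected subgraph is at least $\frac{17}6$ by [4] and less than $3$ by Theorem 2. Our proof gives only a very small $\varepsilon$, which we have not computed.

## References

1. A. Bernshteyn and A. Kostochka, On the number of edges in a graph with no $(k+1)$-connected subgraphs, *Discrete Math.* 339 (2016), 682–688.
2. J. Carmesin, Large highly connected subgraphs in graphs with linear average degree, arXiv:2003.00942.
3. M. Krone, Sufficient average degree conditions for the existence of large highly connected subgraphs, arXiv:2511.08256.
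4. M. Krone, Sufficient minimum degree conditions for the existence of highly connected or edge-connected subgraphs, arXiv:2508.07997.
5. L. Lovász, On the Shannon capacity of a graph, *IEEE Trans. Inform. Theory* 25 (1979), 1–7.
6. W. Mader, Existenz $n$-fach zusammenhängender Teilgraphen in Graphen genügend großer Kantendichte, *Abh. Math. Sem. Univ. Hamburg* 37 (1972), 86–97.
7. W. Mader, Connectivity and edge-connectivity in finite graphs, in *Surveys in Combinatorics*, London Math. Soc. Lecture Note Ser. 38 (1979), 66–95.
8. R. Yuster, A note on graphs without $k$-connected subgraphs, *Ars Combin.* 67 (2003), 231–235.
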